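\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\f}{\mathfrak f}
\newcommand{\g}{\mathfrak g}
\newcommand{\id}{{\sf id}}
\newcommand{\intr}{\operatorname{int}}
\def\Re{{\sf Re}\,}
\def\Im{{\sf Im}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Bounded attracting Fatou components]{Automorphisms of $\C^k$ with a bounded invariant non-recurrent attracting Fatou component}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F80; Secondary 32H50, 32M17, 32E30}
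\keywords{Fatou components; holomorphic automorphisms; Runge domains}

\begin{abstract}
For every $k\ge3$ we construct automorphisms of $\C^k$ with a bounded invariant Fatou component on which all orbits converge to a boundary point. The component can be biholomorphic to the ball, or have non-zero cohomology in degree $k-1$, and its boundary can be smooth and strongly pseudoconvex outside two points. If boundedness is not required, we obtain every translation invariant domain whose quotient is a pseudoconvex Runge domain in $\C^*\times\C^{k-1}$.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The {\sl Fatou set} of a holomorphic automorphism $F$ of $\C^k$ consists of the points near which the iterates $F^n$ form a normal family. A connected component $\Omega$ of this set is a {\sl Fatou component}, and it is {\sl invariant} when $F(\Omega)=\Omega$. We say that it is {\sl attracting} if the iterates converge on $\Omega$ to a single point, and {\sl non-recurrent} if that point lies on $\partial\Omega$.

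The basin of an attracting fixed point is a copy of $\C^k$ \cite{RR}. Every attracting component is Runge \cite{Ue}, so it has no complex cohomology in degrees $\ge k$ \cite{Se}. F. Bracci, J. Raissy and B. Stens\o nes \cite{BRS} showed that degree $k-1$ is attained, by a non-recurrent component biholomorphic to $\C\times(\C^*)^{k-1}$. J. Reppekus \cite{Re} then obtained all the products $\C^{k-m}\times(\C^*)^m$ with $m<k$, and asked whether anything else can occur; see also \cite{BBP}. All these components are swept out by entire curves, and so are unbounded. Bounded or hyperbolic Fatou components of other kinds are known: L. Boc Thaler \cite{Bo} realized bounded convex domains as wandering components, and V. Beltrami, A. M. Benini and A. Saracco \cite{BBS} found cycles of escaping components biholomorphic to the bidisc.

We show that attracting components can be bounded, with prescribed complex structure, dynamics and boundary. For $(\zeta,Y)\in\C\times\C^{k-1}$ let
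\[
T(\zeta,Y):=(\zeta+1,Y),\qquad \pi(\zeta,Y):=(e^{2\pi i\zeta},Y)\in\X:=\C^*\times\C^{k-1}.
\]

\begin{theorem}\label{main}
Let $k\ge3$, let $D\subset\C^k$ be a domain with $T(D)=D$, and let $N:=\pi(D)$.
\begin{enumerate}
\item If $N$ is pseudoconvex and Runge in $\X$, then there are an automorphism $F$ of $\C^k$, an invariant non-recurrent Fatou component $\Omega$ of $F$ attracted to $0$, and a biholomorphism $\Psi\colon D\to\Omega$ with $F\circ\Psi=\Psi\circ T$.
\item If $\overline N$ is compact and $\mathcal O(\X)$-convex, and $N$ is its interior, then the same holds with $\Omega$ {\bf bounded}. Moreover, $\Psi$ and all its derivatives extend continuously to $\overline D$, where $\Psi$ is injective with invertible differential. Uniformly on $\overline D$, the map $\Psi$ tends to $0$ as $\Re\zeta\to+\infty$, and to a repelling fixed point as $\Re\zeta\to-\infty$.
\end{enumerate}
\end{theorem}

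In particular, the top degree found in \cite{BRS} is attained by bounded components:

\begin{corollary}\label{cor1}
Let $k\ge3$. There are automorphisms of $\C^k$ with a bounded, invariant, non-recurrent, attracting Fatou component $\Omega$, whose boundary is a smooth strongly pseudoconvex hypersurface outside two points, and which has either one of the following properties:
\begin{enumerate}
\item there is a biholomorphism of the unit ball onto $\Omega$ which extends to a homeomorphism of the closures;
\item $H^{k-1}(\Omega,\C)\ne0$.
\end{enumerate}
\end{corollary}

Such maps are never polynomial. Indeed, a map with constant Jacobian and a bounded invariant domain preserves volume. Part (1) of the theorem gives, for $k\ge3$, a large family of negative answers to the question of Reppekus:

\begin{corollary}\label{cor2}
Let $k\ge3$. The following are biholomorphic to invariant non-recurrent attracting Fatou components of automorphisms of $\C^k$: the products $\C\times D'$ and $\D\times D'$, for every pseudoconvex Runge domain $D'\subset\C^{k-1}$, and every convex domain invariant under a non-zero translation. A bounded convex domain with $C^1$ boundary is biholomorphic to such a component if and only if its automorphism group is not compact.
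\end{corollary}

For instance, $D'$ can be any of the Runge tubes of F. Forstneri\v c and E. F. Wold \cite{FW}.

Theorem \ref{main} has two limitations. Its proof needs three variables, and we make no claim for $k=2$. Also, it is not a classification. The component of \cite{BRS} has quotient $(\C^*)^k$ (see \cite{Re}), which is not a Runge domain in $\X$, so that example complements ours.

Our maps are limits of automorphisms which rotate a hyperplane and are parabolic transversally to it. Maps of this kind were studied in \cite{JL,BBP}. We change their rotation number infinitely often, in the spirit of the Anosov--Katok method \cite{AK}; see \cite{FMS} for attracted orbits obtained in this way in the Gevrey category. We use shears as in Anders\'en--Lempert theory \cite{An,AL}, and the limit process is a form of the push-out method \cite{DE,St}. The idea of delimiting a Fatou component by sending away points close to its boundary is used in \cite{Bo}. The main new ingredient is Proposition \ref{step}, which compresses a bundle of orbits close to the fixed point fast enough for the construction to be repeated.

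\section{Outline of the proof}

We work with automorphisms of the form
\[
(t,z_1,z_2,w)\longmapsto\big(t-\tfrac15t^6+\cdots,\ z_1,\ e^{-2\pi ip/q}z_2,\ w\big)+O(t^l).
\]
Such a map is conjugate to $T$ on a copy of $\C^k$, where $t\approx\zeta^{-1/5}$. Inside this copy we follow a thin tube of orbits on which $z_1$ is close to a multiple of $e^{2\pi i\zeta}$ and $u=z_1^pz_2^q$ is almost constant (Section \ref{models}).

The monomials in $z_1$, $u$ and $w$ are resonant. Added with very small coefficients, they have a large effect on the tube after a long time. We use them first to apply a prescribed shear, and then to move the tube towards the origin while compressing it in the direction of $u$. Finally we replace $p/q$ by $(ap-1)/(aq)$, with $a$ large. The added terms are then no longer resonant, and the new map is conjugate to one of the original form. The new monomial $u^a/z_1$ is almost constant on the tube only if the compression factor is $o(1/a)$. This is guaranteed by a differential equation, studied in Section \ref{ode} and used in Section \ref{change}.

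In Section \ref{expel} we compose shears so as to send a given point far from the origin while a holomorphically convex part of the tube stays close to it. In Section \ref{source} we make the tube start at a repelling fixed point. This property is stable and yields boundedness. We pass to the limit in Section \ref{limit}.

\section*{Notations and conventions}

We fix $k\ge3$ and $l:=2k+30$, and $|\cdot|$ is the maximum norm. Automorphisms carry the topology of locally uniform convergence, which is completely metrizable. We write $f\asymp g$ if $f/g$ lies between two positive constants.

On the dynamical space we use coordinates $(t,z)$, with $z=(z_1,z_2,w)$ and $w\in\C^{k-3}$. We let $\partial_j:=\partial/\partial z_j$, $\Sigma:=\{t=0\}$ and $\tau:=t^{-5}$. For maps defined near $\Sigma$, the notation $f\equiv g$ means that $f-g$ is divisible by $t^l$. The time-one map of a vector field $\xi$ is $\exp\xi$. We let
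\[
\xi_0:=-\tfrac15t^6\partial_t,\qquad R_\omega^sz:=(e^{2\pi is}z_1,e^{-2\pi i\omega s}z_2,w)\quad(s\in\C),
\]
so that $\tau\circ\exp\xi_0=\tau+1$. We also write $R_\omega(t,z):=(t,R_\omega^1z)$. The group of automorphisms $(t,z)\mapsto(t,h(t,z))$ with $h(0,z)=z$ is denoted by $\mathcal H$.

On the model space we use coordinates $(\zeta,Y)$, with $Y=(Y_1,Y_2,Y')$, and we let $B_M:=\{|\Re\zeta|\le M,\ |\Im\zeta|\le M,\ |Y|\le M\}$.

\section{The model maps and their basins}\label{models}

For $d\ge1$, let $\g_d$ be the space of vector fields $\sum_{m=1}^{l-1}t^mV_m(z)$, where $V_m$ is a polynomial vector field on $\C^{k-1}$ of degree at most $md+1$. Modulo $t^l$, it is a nilpotent Lie algebra.

\begin{lemma}\label{jets}
{\rm(a)} For $j\ge2$, $c\in\C$ and every $l'$, there is an automorphism of $\C^k$ of the form $\exp(ct^{j+1}\partial_t)+O(t^{l'})$.

{\rm(b)} There is a continuous map $S\colon\g_d\to\mathcal H$ with $S(0)=\id$ and $S(\xi)\equiv\exp\xi$.
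\end{lemma}

\begin{proof}
Let $\mathfrak J_m$ consist of the holomorphic vector fields whose $t$-component is divisible by $t^{m+1}$ and whose $z$-components are divisible by $t^m$. Then $[\mathfrak J_m,\mathfrak J_n]\subset\mathfrak J_{m+n}$. Hence a finitely generated subalgebra of $\mathfrak J_1/\mathfrak J_{l'}$ is finite dimensional and nilpotent. Modulo $t^{l'}$, its time-one maps compose according to the law of the associated Lie group.

(a) The fields $V_1:=te^{-z_1}z_2(\partial_1+t\partial_t)$, $V_2:=t^{j-1}e^{z_1}\partial_2$, $t^j\partial_1$ and $t^jz_2\partial_2$ are complete and belong to $\mathfrak J_1$. Moreover
\[
t^{j+1}\partial_t=[V_2,V_1]-t^j\partial_1+jt^jz_2\partial_2 .
\]
A connected Lie group is generated by the one-parameter subgroups of any set of generators of its Lie algebra. So a finite composition of flows of these four fields has the required form.

(b) On $\C^n$, $n\ge2$, every polynomial vector field is a sum of complete polynomial fields of no larger degree \cite{An,AL}. Thus $\g_d$ has a basis of complete fields $t^mV(z)$, which we order by $m$. Write $\exp\xi$ in the corresponding canonical coordinates of the second kind, and let $S(\xi)$ be the resulting composition of flows.
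\end{proof}

\begin{definition}
Let $0<p<q$ be integers, not necessarily coprime, and let $\omega:=p/q$. We denote by $\F(\omega)$ the set of automorphisms $F=H\circ G\circ H^{-1}$ with $H\in\mathcal H$ and $G\equiv R_\omega\circ\exp\xi_0$.
\end{definition}

By Lemma \ref{jets}, this set is not empty. Its elements satisfy
\begin{equation}\label{clock}
F|_\Sigma=R_\omega|_\Sigma,\qquad t\circ F\equiv t\circ\exp\xi_0 .
\end{equation}
The next lemma disposes of the terms $O(t^l)$.

\begin{lemma}\label{shadow}
Let $O\subset\R\times\C^{k-1}$ be open and bounded, let $O'\subset O$ be compact, and let $A\ge1$. There is $C>0$ with the following property. Let $G$ be an automorphism, and let $\Theta$ be a holomorphic map from $\{\Re\zeta>A,\ (\Im\zeta,Y)\in O\}$ to $\C^k$ such that
\[
|\Theta|\le A,\quad|\det d\Theta|\ge A^{-1}|\zeta|^{-(k+12)/5},\quad|G\circ\Theta-\Theta\circ T|\le A|\zeta|^{-l/5}.
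\]
If $m=(\zeta,Y)$ satisfies $\Re\zeta>C$ and $(\Im\zeta,Y)\in O'$, then there are points $m_n$ such that $G^n(\Theta(m))=\Theta(m_n)$, the sequence $T^{-n}(m_n)$ converges, and $|T^{-n}(m_n)-m|\le C/\Re\zeta$.
\end{lemma}

\begin{proof}
Let $\nu:=(k+12)/5$, and suppose that $m_n=(\zeta_n,Y_n)$ stays at a definite distance from the boundary. By the Cauchy estimates and the inverse function theorem, $\Theta$ has a local inverse at $T(m_n)$, defined on a ball of radius $c|\zeta_n|^{-2\nu}$ and with Lipschitz constant $O(|\zeta_n|^\nu)$. Since $l/5>2\nu$ and $l/5>\nu+2$, we find $m_{n+1}$ with $|m_{n+1}-T(m_n)|\le|\zeta_n|^{-2}$, provided $\Re\zeta_n$ is large. These errors add up to $O(1/\Re\zeta)$, so the induction continues.
\end{proof}

Let $\Theta_0(\zeta,y):=(\zeta^{-1/5},R_\omega^\zeta y)$ for $\Re\zeta>0$, and let $\Lambda_0(t,z):=(\tau,R_\omega^{-\tau}z)$. Then $\Lambda_0\circ\Theta_0=\id$, and $\Theta_0$ conjugates $T$ to $R_\omega\circ\exp\xi_0$.

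\begin{proposition}\label{basin}
Let $F\in\F(\omega)$. Consider the points $m$ whose orbit satisfies $\arg t\to0$ and for which
\[
\Lambda(m):=\lim_{n\to\infty}T^{-n}\big(\Lambda_0(F^n(m))\big)
\]
exists. They form an open set, which $\Lambda$ maps biholomorphically onto $\C^k$. The inverse $\Phi_F$ satisfies $F\circ\Phi_F=\Phi_F\circ T$. Moreover $\Lambda_0\circ\Phi_F-\id\to0$ as $\Re\zeta\to+\infty$, uniformly for bounded $\Im\zeta$ and $y$.
\end{proposition}

\begin{proof}
An element of $\mathcal H$ preserves $t$ and changes $z$ by $O(t)$, so it does not affect these limits. We may therefore assume that $F\equiv R_\omega\circ\exp\xi_0$. We apply Lemma \ref{shadow} to $\Theta_0$. On every set $\{\Re\zeta>C_M,\ |\Im\zeta|<M,\ |y|<M\}$, the map $\Lambda\circ\Theta_0$ is then defined and holomorphic, and equals $\id+O(1/\Re\zeta)$.

The orbit of any point where $\Lambda$ is defined enters the image of one of these sets, and $\Lambda\circ F=T\circ\Lambda$. Far to the right, $\Lambda\circ\Theta_0$ is injective on balls of a fixed radius and its image covers their centers. Injectivity and surjectivity of $\Lambda$ follow by iteration.
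\end{proof}

\begin{definition}
A {\sl framed map} consists of integers $0<p<q$, a map $F\in\F(p/q)$ and a {\sl frame} $\f=(c_1,c_2,\eta_1,\eta_2,\eta_3)\in(\C^*)^5$. We associate with it the maps
\begin{equation}\label{frame}
\begin{gathered}
y_\f(Y):=(c_1e^{x_1},c_2e^{x_2},\eta_3Y'),\qquad \Psi(\zeta,Y):=\Phi_F(\zeta,y_\f(Y)),\\
\text{where}\quad x_1=\eta_2Y_2-\eta_1Y_1,\qquad px_1+qx_2=\eta_1Y_1 .
\end{gathered}
\end{equation}
\end{definition}

The map $\Psi$ is entire and $F\circ\Psi=\Psi\circ T$. If $|Y|<1/|\f|$ then $|x_1|,|x_2|<2$. Hence $\Psi$ is injective on $\{|Y|<1/|\f|\}$, and
\begin{equation}\label{tail}
\limsup_{n\to\infty}\ \sup_{\Psi(B_M)}|F^n|\le C_M|\f|\qquad\text{if }|\f|<1/M,
\end{equation}
where $C_M$ depends only on $M$.

\section{An auxiliary differential equation}\label{ode}

What matters in the next lemma is that the exponent $11/2$ is larger than $5$.

\begin{lemma}\label{W}
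There are $\beta,\delta,\rho_0\in(0,\frac12)$ and $C>0$ with the following property. Let $E(\sigma):=e^{i\beta\sigma^5}$. For $0<\rho<\rho_0$ and $x\in\C$ with $|x|<\delta$, the solution of
\[
W'=(\sigma-4)E+\frac{5\sigma E^2}{W},\qquad W(0)=\rho e^{-x},
\]
exists for all $\sigma\ge0$ and converges as $\sigma\to\infty$, uniformly in $\rho$ and $x$. With $\mu:=\min\{\rho+\sigma,1\}$, it satisfies
\begin{equation}\label{West}
C^{-1}\mu\le|W|\le C\mu,\qquad C^{-1}(\rho/\mu)^7\le|\partial_x\log W|\le C(\rho/\mu)^{11/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $U:=\sigma E/W$. Then
\begin{align}
\sigma U'&=U(1-U)(1+5U)-\sigma U^2+5i\beta\sigma^5U,\label{U}\\
\partial_xW&=-\rho e^{-x}\exp\Big(-\int_0^\sigma5U(s)^2\,\frac{ds}s\Big).\label{dW}
\end{align}
We follow the solution on four intervals, and choose the constants in the order $K,\delta,S,\beta,\rho_0$.

{\sl The interval $[0,K\rho]$.} Put $\sigma=\rho s$ and $W=\rho\widetilde W$. As $\rho,x\to0$, uniformly in $\beta\in[0,1]$, the problem tends to $\widetilde W'=-4+5s/\widetilde W$, $\widetilde W(0)=1$. For the limit problem, $U=s/\widetilde W$ solves $sU'=U(1-U)(1+5U)$ and increases from $0$ to $1$. Hence there are $K$ and $\delta$ such that, for small $\rho$, we have $|W|\asymp\rho$ on $[0,K\rho]$ and $|U(K\rho)-1|<1/100$.

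{\sl The interval $[K\rho,\sigma_0]$, where $\sigma_0:=1/200$.} The right-hand side of \eqref{U} points inwards along the boundary of the disc $|U-1|\le1/100$. On this disc its $U$-derivative has real part at most $-5$. So $U$ stays in the disc, $|W|\asymp\sigma$, and $4.8\le\Re(5U^2)\le5.2$. Together with \eqref{dW}, this proves \eqref{West} on $[0,\sigma_0]$. If $U^0$ denotes the real solution obtained for $\beta=x=0$, then
\[
|U(\sigma_0)-U^0(\sigma_0)|\le(K\rho/\sigma_0)^5+\beta .
\]
Thus, as $\beta,\rho\to0$, the value $W(\sigma_0)$ approaches the real interval $I:=[\sigma_0/2,2\sigma_0]$, uniformly in $x$.

{\sl The interval $[\sigma_0,S]$.} For $\beta=0$, the solutions with $W(\sigma_0)\in I$ remain positive. They satisfy $W\ge(\sigma-4)^2/2$ for $\sigma\ge4$, and hence $W=\sigma^2/2+O(\sigma)$. Let $J(\sigma):=\int_0^\sigma sE(s)\,ds$. Given a large $S$, continuous dependence shows the following for $\beta$ and $\rho$ small: $W$ exists and is bounded away from $0$ on $[\sigma_0,S]$, and $|W(S)-J(S)|\le C_0S$, with $C_0$ an absolute constant.

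{\sl The interval $[S,\infty)$.} Assume that $\sigma_1:=\beta^{-1/5}\ge S$, and let $\nu:=\min\{\sigma,\sigma_1\}$. The integral $\int_0^\lambda s^{-3/5}\sin s\,ds$ is positive for all $\lambda\in(0,\infty]$. By a change of variables, $|J|\ge c_0\nu^2$ with $c_0>0$ absolute. As long as $|W|\ge c_0\nu^2/2$, we have $W'=O(\sigma)$ and
\[
\int_S^\sigma E\,ds=O(\nu),\qquad\int_S^\nu\frac{sE^2}W\,ds=O(\log\nu).
\]
Moreover, writing $sE^2=(E^2)'/(10i\beta s^3)$ and integrating by parts, we get
\begin{equation}\label{parts}
\int_\sigma^{\sigma'}\frac{sE^2}{W^j}\,ds=O(\sigma_1/\sigma)\qquad(\sigma_1\le\sigma\le\sigma',\ j=1,2).
\end{equation}
All these constants are absolute, so $|W-J|\le C_1\nu$ with $C_1$ absolute. If $S$ is large, this improves the assumed lower bound on $|W|$, which therefore holds for all $\sigma\ge S$.

Now fix $\beta$. Then $|W|\asymp1$ on $[\sigma_0,\infty)$, and \eqref{parts} with $j=1$ gives the uniform convergence of $W$. By \eqref{parts} with $j=2$, the part of the integral in \eqref{dW} beyond $\sigma_0$ is bounded. This completes the proof of \eqref{West}.
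\end{proof}

\section{Changing the rotation number}\label{change}

For a polynomial $g$ in $v,v^{-1},Y_1,Y'$, let
\[
e_g(\zeta,Y):=\big(\zeta,\ Y_2+g(e^{2\pi i\zeta},Y_1,Y'),\ Y_1,\ Y'\big).
\]

\begin{proposition}\label{step}
Given $g$ and $M\ge1$, there is $C>0$ with the following property. For every framed map $(F,\f)$ with $|\f|\le1/C$ there are framed maps $(F_a,\f_a)$, indexed by the large integers $a$, such that:
\begin{enumerate}
\item $F_a\to F$, the third entry of $\f_a$ is $-\eta_2$, and its other entries tend to $0$;
\item $\Psi=\Psi_a\circ\kappa_a$ on $B_M$, where $\kappa_a$ is holomorphic near $B_M$ and $|\kappa_a-e_g|\le C|\f|$ on $B_M$;
\item $|F_a^n-F^n|\le C|\f|$ on $\Psi(B_M)$ for all $n\ge0$.
\end{enumerate}
If $g=0$ and $m^*=(\zeta^*,Y^*)$ satisfies $M+1<|Y_1^*|<\delta/|\f|-1$, we can also arrange that:
\begin{enumerate}
\item[(4)] $|F_a^{n_a}(\Psi(m^*))|>1$ for some integers $n_a\to\infty$.
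\end{enumerate}
\end{proposition}

\begin{proof}
The constants in $O(|\f|)$ will depend only on $g$ and $M$. Other constants may depend on $(F,\f)$ and $m^*$, but not on $a$. The symbol $o(1)$ refers to $a\to\infty$. Write $F=H\circ G\circ H^{-1}$ as in the definition of $\F(\omega)$, and put
\[
u:=z_1^pz_2^q,\qquad u_0:=c_1^pc_2^q,\qquad x:=\eta_1Y_1 .
\]

\smallskip
{\sl Step 1: the shear.} Let $O:=\{|\Im\zeta|<M+1,\ |Y|<M+1\}$, on which we may assume $|x|<\delta/2$. If (4) is required, we add to $O$ the unit neighborhood of $(\Im\zeta^*,Y^*)$, and we replace $g=0$ by $A(Y_1/Y_1^*)^j$. Here $\eta_2A$ is a large positive number, and $j$ is then so large that $|g|\le|\f|$ for $|Y_1|\le M+1$.

Choose a linear combination $\gamma$ of monomials $z_1^iu^jw^\alpha$, with $j\ge1$ and $i+pj\ge p$, which differs by at most $|\eta_2||\f|$ from
\[
\eta_2\,g\Big(\frac{z_1}{c_1},\frac1{\eta_1}\log\frac u{u_0},\frac w{\eta_3}\Big)+\Big(1+\frac1{2p}\Big)\log\frac u{u_0}
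\]
on the set where $|\log(u/u_0)|\le\delta$, $\big|\log|z_1/c_1|\big|\le2\pi(M+2)$ and $|w/\eta_3|\le M+1$. This only requires approximating finitely many functions of $u$ on a disc not containing $0$. Thus $\gamma$ is a polynomial in $z$ divisible by $u$. In case (4) we take it to depend on $u$ alone.

For $(\Im s,Y)\in O$, consider the problem
\[
\frac{dZ^*}{d\lambda}=\gamma,\qquad Z^*(0)=\eta_2Y_2-\Big(1+\frac1{2p}\Big)x,
\]
where $\gamma$ is evaluated at $z_1=c_1e^{2\pi is+Z^*+x/2p}$, $u=u_0e^x$ and $w=\eta_3Y'$. If $|\f|$ is small, it has a bounded solution on $[0,1]$. For $|\Im s|,|Y|<M+1$ we have
\begin{equation}\label{Zstar}
Z^*=O(|\f|),\qquad Z^*(1)=\eta_2\big(Y_2+g(e^{2\pi is},Y_1,Y')+O(|\f|)\big).
\end{equation}
At $m^*$, the real part of $Z^*(1)$ is as large as we wish, by the choice of $A$.

\smallskip
{\sl Step 2: the new map.} Let
\[
r:=\log a,\quad b:=\Big(\frac{\beta a}{2\pi}\Big)^{1/5},\quad\rho:=\frac rb,\quad c:=\frac1{5\log r},\quad\omega':=\frac{ap-1}{aq}.
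\]
Note that $c\to0$ and $a\rho^{11/2}\to0$. Define
\begin{gather*}
\Xi_1:=\frac{z_1\partial_1}{2p}+\frac{z_2\partial_2}{2q}+w\cdot\partial_w,\qquad\Xi_2:=z_1\partial_1-\frac pqz_2\partial_2,\\
\varphi:=\Big(\frac{4t^4}{5r}-\frac{t^3}{5rb}\Big)\frac u{u_0}-\frac{t^3}{r^2}\frac{u^2}{u_0^2},\qquad
\xi_a:=\xi_0+\frac{2\pi i}{aq}z_2\partial_2+\varphi\,\Xi_1+c\,t^5\gamma\,\Xi_2 .
\end{gather*}
The {\sl weight} of a monomial vector field is its exponent in $z_2$, decreased by one if the field is a multiple of $\partial_2$. Let $\g^+\subset\g_d$ be spanned by the monomial fields of weight $qj$ with $j\ge1$. For a large $d$ independent of $a$, the last two terms of $\xi_a$ lie in $\g^+$, and they tend to $0$.

Modulo $t^l$, the Lie algebra $\g^+$ is normalized by the commuting fields $\xi_0$ and $z_2\partial_2$. Hence
\[
\exp\xi_a\equiv\exp\xi_0\circ\exp\big(\tfrac{2\pi i}{aq}z_2\partial_2\big)\circ\exp\xi_a',\qquad\text{where }\xi_a'\in\g^+\text{ and }\xi_a'\to0 .
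\]
We set
\[
G_a:=G\circ\exp\big(\tfrac{2\pi i}{aq}z_2\partial_2\big)\circ S(\xi_a'),\qquad F_a:=H\circ G_a\circ H^{-1}.
\]
Then $F_a\to F$. By the Schwarz lemma,
\begin{equation}\label{Ga}
G_a=R_\omega\circ\exp\xi_a+O(t^l)
\end{equation}
for small $t$ and bounded $z$, uniformly in $a$.

We also have $G_a\equiv R_{\omega'}\circ\exp\xi_0\circ\exp\xi_a'$. The eigenvalues of $R_{\omega'}$ on $\g^+$ have the form $e^{\pm2\pi ij/a}$ with $1\le j\le ld$, so they differ from $1$ when $a>ld$. As in the Poincar\'e--Dulac procedure, conjugation by maps $S(t^mV)$, with $t^mV\in\g^+$ and $m=1,\dots,l-1$, removes $\xi_a'$ order by order. Thus $F_a\in\F(\omega')$.

\smallskip
{\sl Step 3: the flow of $\xi_a$.} Here $\tau$ is an independent variable and $\sigma:=\tau^{1/5}/b$, so that $E(\sigma)=e^{2\pi i\tau/a}$. For $(\Im s,Y)\in O$, let $X(\tau):=\log(\rho/W(\sigma))$, with $W$ as in Lemma \ref{W} and $X(0)=x$. Put
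\begin{gather*}
y(\tau):=\big(c_1e^{Z+X/2p},\ c_2e^{X/2q-pZ/q},\ \eta_3Y'e^{X-x}\big),\qquad z(\tau):=R_\omega^{s-\tau}R_{\omega'}^\tau\,y(\tau),\\
\text{where}\quad\frac{dZ}{d\tau}=\frac c\tau\,\gamma(z(\tau)),\qquad Z(1)=Z^*(0).
\end{gather*}
Along this curve, $z_1=e^{2\pi is}y_1$ and $u=u_0Ee^X$. The equation for $W$ says precisely that $dX/d\tau=\varphi(\tau^{-1/5},u)$. Since $\Xi_1u=u$ and $\Xi_2u=0$, it follows that $\tau\mapsto(\tau^{-1/5},z(\tau))$ is an integral curve of $\xi_a$. The function $y$ is $1$-periodic in $s$. By \eqref{West}, for $\tau\ge1$,
\begin{equation}\label{Xest}
C^{-1}\tau^{-1/5}\le|e^X|\le C,\qquad|\partial_xX|\ge C^{-1}\tau^{-7/5},
\end{equation}
with $C$ absolute.

We claim that $Z$ exists for all $\tau\ge1$, that it converges as $\tau\to\infty$ uniformly in all parameters, and that
\begin{equation}\label{Z}
Z(\tau)=Z^*(\min\{c\log\tau,1\})+o(1)\qquad\text{uniformly.}
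\end{equation}
Let $\tau_1:=r^5/\log r$, so that $c\log\tau_1\to1$. On $[1,\tau_1]$ we have $\sigma/\rho=o(1)$, hence $X=x+o(1)$ and $E=1+o(1)$. There \eqref{Z} follows from Gronwall's inequality in the variable $\lambda=c\log\tau$.

On $[\tau_1,b^5]$, as long as $Z$ stays bounded, $\gamma=O(|u|)=O(\min\{1,r\tau^{-1/5}\})$. So $Z$ varies by $O(c\log\log r)=o(1)$.

Finally, for $\sigma\ge1$,
\[
\frac{dZ}{d\sigma}=\frac{5c}\sigma\sum_{j\ge1}E^j\Gamma_j,
\]
where the finitely many $\Gamma_j$ are fixed polynomials in $y$ and $e^{\pm2\pi is}$. As long as $Z$ stays bounded, $\Gamma_j=O(1)$ and $d\Gamma_j/d\sigma=O(\sigma)$. An integration by parts shows that $Z$ changes by $O(c\sigma^{-3})$ after time $\sigma$. The claim follows. Also, for large $a$,
\begin{equation}\label{dZ}
|\partial Z(\tau)/\partial Z(1)|=\Big|\exp\int_1^\tau O(c)\frac{d\tau'}{\tau'}\Big|\ge\tau^{-1/5}.
\end{equation}

When $\Im\tau$ and $Z$ are bounded and $\Re X$ is bounded above, the right-hand sides of the equations for $X$ and $Z$, and their derivatives in $X$ and $Z$, are $O(|\tau|^{-3/5})$. Hence the solutions continue holomorphically to any given horizontal strip, for $\Re\tau$ larger than a constant independent of $a$. Passing from $\Re\tau$ to $\tau$ changes $X$ and $Z$ by $O(|\tau|^{-3/5})$, and changes the derivatives in \eqref{Xest} and \eqref{dZ} by a factor $1+O(|\tau|^{-3/5})$.

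\smallskip
{\sl Step 4: the orbits of $F_a$.} Define
\[
\Theta_a(\zeta,Y):=\big(\zeta^{-1/5},\ R_{\omega'}^\zeta\,y(\zeta)\big),\qquad\text{with }s=\zeta .
\]
By Step 3, the maps $\Theta_a$ are uniformly bounded and $R_\omega\circ\exp\xi_a\circ\Theta_a=\Theta_a\circ T$. Their differential has a triangular structure, and
\[
|\det d\Theta_a|\asymp|\zeta|^{-6/5}\,|y_1y_2|\,|e^X|^{k-3}\,|\partial_xX|\,|\partial Z/\partial Z(1)|\ge C^{-1}|\zeta|^{-(k+12)/5}.
\]
In view of \eqref{Ga}, Lemma \ref{shadow} applies to $G_a$ and $\Theta_a$, uniformly in $a$.

We have $G_a\to G$ and $\Theta_a(\zeta,Y)\to\Theta_0(\zeta,y_\f(Y))$ locally uniformly. Let $m\in B_M$, or $m=m^*$. If $n_0$ is large, and then $a$ is large, Proposition \ref{basin} shows that $G_a^{n_0}(H^{-1}(\Psi(m)))$ is the image under $\Theta_a$ of a point close to $T^{n_0}(m)$. Let $n_0=n_0(a)$ tend to infinity slowly enough. Lemma \ref{shadow} then gives
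\begin{equation}\label{orbit}
F_a^n(\Psi(m))=H(\Theta_a(m_n)),\qquad T^{-n}(m_n)=m+o(1)\qquad(n\ge n_0),
\end{equation}
uniformly in $m$ and $n$. Moreover $T^{-n}(m_n)$ converges to a point $m_\infty=m+o(1)$.

We may assume that $F_a^n-F^n=o(1)$ on $\Psi(B_M)$ for $n\le n_0$. For $n\ge n_0$ both orbits are $O(|\f|)$, by \eqref{tail}, \eqref{Zstar}, \eqref{Xest}, \eqref{Z} and \eqref{orbit}. This proves (3). At $m^*$, and for $n=\lfloor\tau_1\rfloor$, we have $X=x+o(1)$ and $Z=Z^*(1)+o(1)$. So $|z_1|>1$ if $\eta_2A$ was chosen large enough, which proves (4).

\smallskip
{\sl Step 5: the new frame.} Let $X_\infty(x)$, $Z_\infty$ and $y_\infty$ be the limits as $\tau\to\infty$, and let $\Delta(x):=X_\infty(x)-X_\infty(0)$. By \eqref{West}, $\Delta'\ne0$ and $a\Delta'\to0$ uniformly. Each map $x\mapsto X(\tau)$ is injective, so $\Delta$ is univalent on $|x|<\delta$ by Hurwitz's theorem. By Koebe's distortion theorem, $\Delta(x)/\Delta'(0)=x+O(x^2)$ for $|x|\le\delta/2$, with an absolute constant.

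We attach to $F_a$ the integers $p':=ap-1$, $q':=aq$ and the frame
\[
\f_a:=\big(c_1e^{X_\infty(0)/2p},\ c_2e^{X_\infty(0)/2q},\ -\eta_2,\ a\eta_1\Delta'(0),\ \eta_3e^{X_\infty(0)}\big).
\]
Since $e^{X_\infty(0)}=O(\rho)$, property (1) holds.

The first two coordinates of $y_\infty$ are obtained from the first two entries of $\f_a$ by multiplying by $e^{x_1}$ and $e^{x_2}$, where
\[
x_1=Z_\infty+\Delta/2p,\qquad p'x_1+q'x_2=a\Delta-x_1 .
\]
Comparing with \eqref{frame}, we find $y_\infty=y_{\f_a}(\widehat Y)$, where
\[
\widehat Y_1=\frac{Z_\infty+\Delta/2p-a\Delta}{\eta_2},\qquad\widehat Y_2=\frac{\Delta(x)}{\eta_1\Delta'(0)},\qquad\widehat Y'=Y'e^{\Delta-x}.
\]
By \eqref{orbit} and Proposition \ref{basin}, $\Psi(m)=\Psi_a(\zeta,\widehat Y)$, where $\zeta=s$ and $Y$ are the coordinates of $m_\infty$. By \eqref{Zstar} and \eqref{Z},
\[
(\zeta,\widehat Y)=e_g(m)+O(|\f|)+o(1).
\]
For small $|\f|$, this point lies in the open set $\{|Y|<1/|\f_a|\}$, on which $\Psi_a$ is injective. Hence $\kappa_a:=\Psi_a^{-1}\circ\Psi$ satisfies (2).
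\end{proof}

\section{Expelling a point}\label{expel}

The finite compositions of maps $e_g$ form a group $\mathcal G$. Since $e_0$ exchanges $Y_1$ and $Y_2$, this group contains the shears in either of these variables, with coefficients polynomial in $v^{\pm1}=e^{\pm2\pi i\zeta}$ and in the remaining coordinates of $Y$.

\begin{lemma}\label{separate}
Let $N_0\subset\X$ be compact and $\mathcal O(\X)$-convex, let $m\notin\pi^{-1}(N_0)$, and let $\varepsilon,M>0$. There is $h\in\mathcal G$ such that $|h-\id|<\varepsilon$ on $\pi^{-1}(N_0)$ and $|Y_1(h(m))|>M$.
\end{lemma}

\begin{proof}
Take a polynomial $f$ in $v^{\pm1},Y$ with $f(m)=1$ and $\sup_{N_0}|f|<1$. We may add small multiples of $Y_2$ and of a high power of $Y_2$, and normalize again. So we can assume that $\partial f/\partial Y_2\ne0$ at $m$, and that the leading coefficient of $f$ in $Y_2$ is constant.

Let $\Gamma$ be the irreducible component through $m$ of the curve $\{f=1\}$ in the $(Y_1,Y_2)$-plane through $m$. It projects onto the $Y_1$-line. The Hamiltonian field $\xi_f:=f_{Y_1}\partial_{Y_2}-f_{Y_2}\partial_{Y_1}$ is tangent to $\Gamma$ and has finitely many zeros on it. Hence there are complex numbers $s_i$ such that the composition of the maps $\exp(s_i\xi_f)$ takes $m$ to a point with $|Y_1|>M$.

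Let $P:=f^{n+1}/(n+1)$. The field $\xi_P=f^n\xi_f$ agrees with $\xi_f$ on $\Gamma$, and tends to $0$ near $N_0$ as $n\to\infty$. So for large $n$, the composition of the maps $\exp(s_i\xi_P)$ has the two required properties.

It remains to approximate these maps by elements of $\mathcal G$. The polynomial $P$ is a finite sum of terms $Q(v^{\pm1},Y')(Y_1+\alpha Y_2)^j$, and the Hamiltonian flow of each such term lies in $\mathcal G$. The Lie--Trotter formula now gives the approximation, uniformly on compact sets where the flows are defined.
\end{proof}

\begin{proposition}\label{stage}
Let $N_0\subset\X$ be compact and $\mathcal O(\X)$-convex. Let $K\subset\pi^{-1}(N_0)$ and $Q\subset\C^k\setminus\pi^{-1}(N_0)$ be compact, and let $\varepsilon>0$. There is $\eta>0$ with the following property. For every framed map $(F,\f)$ with $|\f|<\eta$, there are framed maps $(F',\f')$, with $F'$ arbitrarily close to $F$ and $|\f'|$ arbitrarily small, such that:
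\begin{enumerate}
\item $\Psi=\Psi'\circ\kappa$ on $K$, where $\kappa$ is holomorphic near $K$ and $|\kappa-\id|\le\varepsilon$ on $K$;
\item $|F'^n-F^n|\le\varepsilon$ on $\Psi(K)$ for all $n\ge0$.
\end{enumerate}
Given $m^*\in Q$ and $n_0$, we can also arrange that:
\begin{enumerate}
\item[(3)] $|F'^n(\Psi(m^*))|>1$ for some $n\ge n_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{step}(1), an application of that proposition does not increase $|\f|$, and two consecutive applications make it arbitrarily small. Since $e_0\circ e_0=\id$, two applications with $g=0$ give (1) and (2).

To obtain (3) as well, assume that $\varepsilon<1$ and $K\subset B_{M-1}$. By Lemma \ref{separate} and the compactness of $Q$, there is a finite subset of $\mathcal G$ which contains, for each $m^*\in Q$, a map $h=e_{g_j}\circ\dots\circ e_{g_1}$ such that
\[
|h-\id|<\varepsilon/2\ \text{ on }K,\qquad|Y_1(h(m^*))|>M+2 .
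\]
We apply Proposition \ref{step} to $g_1,\dots,g_j$ in turn, on a box containing neighborhoods of all the intermediate images of $K\cup Q$. The composition $\kappa'$ of the resulting maps equals $h+O(|\f|)$ on $K\cup Q$, and the orbits of the points of $\Psi(K)$ change by $O(|\f|)$. The constants depend only on the data of the statement.

If $\eta$ is small, then $\kappa'(K)\subset B_M$ and the point $\kappa'(m^*)$ satisfies the hypothesis of Proposition \ref{step}(4). We apply that statement with $g=0$, and finish with one more application with $g=0$. The last perturbation can be taken so small that the inequality in (3) persists.
\end{proof}

\section{A repelling fixed point}\label{source}

\begin{lemma}\label{repel}
For every $M\ge1$ there are $F\in\F(1/2)$ and a biholomorphic image $P$ of a closed polydisc such that $F^{-1}(P)\subset\intr P$, and such that the backward orbit of $\Phi_F(\zeta,y)$ enters $\intr P$ whenever $|\Im\zeta|\le M$ and $|y|\le e^{-2\pi M}/4$.
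\end{lemma}

\begin{proof}
Let $R:=R_{1/2}$ and fix $G\equiv R\circ\exp\xi_0$. By Lemma \ref{jets}, there is an automorphism which agrees to an arbitrarily high order along $\Sigma$ with $\exp(-\frac15t^{5l+6}\partial_t)$. In the variable $\tau$, this is the time-one map of $\tau^{-l}\partial_\tau$.

Let $b$ be large. Conjugating by the dilation of $t$ which multiplies $\tau$ by $b^{l/(l+1)}$, we obtain an automorphism $A_b\equiv\id$. For $\Re\tau\ge b/3$ and $|z|\le3$, it differs by $O(|\tau|^{-2})$ from the time-one map of $(b/\tau)^l\partial_\tau$, in the coordinates $(\tau,z)$. Indeed, the original variable $\tau b^{-l/(l+1)}$ has modulus at least a constant times $|\tau|^{1/(l+1)}$ there. Let $A_b'(t,z):=(t,\exp(-b^{l-1}t^{5l})z)$, and define $F$ by
\[
F^{-1}:=A_b'\circ A_b\circ G^{-1}.
\]
Then $F\in\F(1/2)$. For $\Re\tau\ge b/2$ and $|z|\le2$, uniformly in $b$, the map $F^{-1}$ is given by
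\begin{equation}\label{back}
\begin{aligned}
\tau&\mapsto\tau-1+(b/\tau)^l+O(b|\tau|^{-2}),\\
z&\mapsto\exp\big(-b^{-1}(b/\tau)^l\big)R^{-1}z+O(|\tau|^{-2}).
\end{aligned}
\end{equation}

Fix a small $\theta>0$ and let $P:=\{|\tau-b|\le\theta b,\ |z|\le1\}$, with $t=\tau^{-1/5}$. On $P$, the main terms of \eqref{back} shrink $|\tau-b|$ by the factor $1-l/2b$ at least, and $|z|$ by the factor $e^{-1/2b}$ at least. The errors are $O(1/b)$ and $O(1/b^2)$ respectively. So $F^{-1}(P)\subset\intr P$ for large $b$.

By Proposition \ref{basin}, the orbit of $\Phi_F(\zeta,y)$ contains points with $\Re\tau$ arbitrarily large, $|\Im\tau|\le M+1$ and $|z|\le1/2$. We iterate backwards from one of them. As long as $\Re\tau\ge(1+\theta/2)b$, each step decreases $\Re\tau$ by an amount between a positive constant and $3$. The main terms of \eqref{back} increase neither $|\Im\tau|$ nor $|z|$. The errors add up to $O(1)$ for $\tau$ and to $O(1/b)$ for $z$. Hence, for large $b$, the orbit enters $P$, and then $\intr P$.
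\end{proof}

\section{The proof of Theorem \ref{main}}\label{limit}

We treat the two parts together. For $L\subset\X$, write $L[j]:=\pi^{-1}(L)\cap\{|\Re\zeta|\le j\}$.

\subsection*{The sets}
In case (1), let $L_j\subset\intr L_{j+1}$ be an exhaustion of $N$ by compact $\mathcal O(\X)$-convex sets. In case (2), let $L_j:=\overline N$. The sets $C_j:=L_j[2j]$ exhaust $D$ in the first case and $\overline D$ in the second.

We choose compact $\mathcal O(\X)$-convex sets $N_j,N_j^+$ with $L_j\subset\intr N_j$ and $N_j\subset\intr N_j^+$, and we put
\[
K_j:=N_j[2j+1],\qquad K_j^+:=N_j^+[2j+1],\qquad Q_j:=(\partial N_j^+)[2j+1].
\]
We also choose $r_j>0$, with $r_1\le1/4$ and $r_{j+1}\le r_j/4$, such that $K_j$ contains the $2r_j$-neighborhood of $C_j$. Making these choices inductively, we can require the following.
\begin{itemize}
\item In case (1), the $2r_j$-neighborhood of $K_j^+$ lies in $C_{j+1}$.
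\item In case (2), $\pi^{-1}(N_{j+1}^+)$ lies within distance $r_j/4$ of $\overline D$.
\end{itemize}
Let $\varepsilon_j:=r_{j+1}^{j+1}/(100k)$. Let $(U_j)$ be a sequence of balls in which every member of a countable basis of $\C^k$ occurs infinitely often.

\subsection*{The induction}
We construct framed maps $(F_j,\f_j)$. Each $|\f_j|$ is so small that:
\begin{itemize}
\item Proposition \ref{stage} applies to $(N_j,K_j,Q_j,\varepsilon_j)$ and to $(N_j^+,K_j^+,\emptyset,\varepsilon_j)$;
\item $\Psi_j$ is injective near $K_j^+$;
\item $\limsup_n\sup_{\Psi_j(K_j^+)}|F_j^n|\le\varepsilon_j$, which is possible by \eqref{tail}.
\end{itemize}
These bounds on $|\f_j|$ are known in advance.

In case (1), $F_1$ is any element of $\F(1/2)$. In case (2), we take it from Lemma \ref{repel}, with $K_1\subset B_M$. If $|\f_1|$ is small, there is then $n_1$ such that
\begin{equation}\label{trap}
F_1^{-1}(P)\subset\intr P,\qquad F_1^{-n_1}(\Psi_1(K_1))\subset\intr P .
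\end{equation}

Given $(F_j,\f_j)$, we obtain $(F_{j+1},\f_{j+1})$ and $\kappa_j$ from Proposition \ref{stage}, as follows.
\begin{itemize}
\item If $\Psi_j(m^*)\in U_j$ for some $m^*\in Q_j$, we call $j$ {\sl expelling}. We use $K=K_j$, the point $m^*$ and $n_0=j$.
\item Otherwise we use $K=K_j^+$.
\end{itemize}
We take the perturbations so small that $F_j$ converges to an automorphism $F$ which still satisfies \eqref{trap} and all the inequalities given by Proposition \ref{stage}(3). Thus
\begin{equation}\label{out}
j\text{ expelling}\quad\Longrightarrow\quad\sup_{U_j}|F^n|>1\ \text{ for some }n\ge j .
\end{equation}

\subsection*{The conjugacy}
On the $r_j$-neighborhood of $C_j$, the map $\kappa_j$ has a holomorphic right inverse $\lambda_j$ with $|\lambda_j-\id|\le\varepsilon_j$, and $\Psi_{j+1}=\Psi_j\circ\lambda_j$. On the $r_j/2$-neighborhood, $\lambda_j-\id$ has Lipschitz constant at most $8k\varepsilon_j/r_j$, by the Cauchy estimates.

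For $i\le j$, the composition $\lambda_{i,j}:=\lambda_i\circ\dots\circ\lambda_j$ is therefore defined on the $r_j/2$-neighborhood of $C_i$. It takes values in $K_i$, and $\lambda_{i,j}-\id$ is $\frac12$-Lipschitz. Moreover
\begin{equation}\label{comp}
\Psi_{j+1}=\Psi_i\circ\lambda_{i,j},\qquad|\lambda_{i,j}-\lambda_{i,j-1}|\le2\varepsilon_j\quad(j>i).
\end{equation}
We have $\sum_j\varepsilon_jr_j^{-n}<\infty$ for every $n$. So $\lambda_{i,j}$ converges on $C_i$, with all its derivatives, to a map $\lambda_{i,\infty}\colon C_i\to K_i$. This map is injective, has invertible differential, and is within $2\varepsilon_i$ of the identity.

It follows that $\Psi:=\lim\Psi_j$ exists on $\bigcup C_i$ and equals $\Psi_i\circ\lambda_{i,\infty}$ on $C_i$. It is injective, holomorphic on $D$, and has the regularity stated in the theorem. Passing to the limit, $F\circ\Psi=\Psi\circ T$.

For $j\ge i$ we have $\Psi(C_i)\subset\Psi_j(K_j)$. Hence Proposition \ref{stage}(2) gives
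\begin{equation}\label{close}
|F^n-F_j^n|\le2\varepsilon_j\quad\text{on }\Psi(C_i),\qquad n\ge0,\ j\ge i .
\end{equation}
By the choice of $\f_j$, it follows that $F^n\to0$ uniformly on each $\Psi(C_i)$.

So $\Omega:=\Psi(D)$ is an invariant domain contained in a Fatou component $V$. By the identity principle, $F^n\to0$ locally uniformly on $V$. By \eqref{clock}, $F$ is a rotation on $\Sigma$. As $V$ is open, this forces $V\cap\Sigma=\emptyset$, and in particular $0\in\partial V$. By \eqref{out}:
\begin{equation}\label{finite}
\text{if }\overline U\subset V,\text{ only finitely many }j\text{ with }U_j=U\text{ are expelling.}
\end{equation}
It remains to prove that $V=\Omega$.

\subsection*{End of the proof in case (1)}
Let $U$ be a ball of the basis which meets $\Omega$ and satisfies $\overline U\subset V$. Since $V$ is connected, it suffices to show that $U\subset\Omega$. Take a large $j$ with $U_j=U$. By \eqref{finite}, it is not expelling.

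The points of $\kappa_j(K_j^+)$ are at distance at least $r_j$ from the complement of $C_{j+1}$. So they belong to the image of $\lambda_{j+1,\infty}$, which is within $2\varepsilon_{j+1}$ of the identity. Therefore
\[
\Psi_j(K_j^+)\subset\Psi(C_{j+1})\subset\Omega .
\]
By \eqref{close} and Proposition \ref{stage}(2), $|F^n-F_j^n|\le2\varepsilon_j$ on $\Psi_j(K_j^+)$ for all $n$.

By \eqref{clock} and the convergence of $F_j$, we have $\tau\circ F_j=\tau+1+O(|\tau|^{-2})$ near the origin, uniformly in $j$. Hence there is $\varrho>0$ such that $\tau-n$ varies by at most $1$ along any $F_j$-orbit which stays in the ball of radius $2\varrho$, off $\Sigma$. Fix $n_0$ such that $|F^n|<\varrho$ on $\overline U$ for all $n\ge n_0$. If $j$ is large and $m=\Psi_j(\zeta,Y)\in U$ with $(\zeta,Y)\in K_j^+$, then Proposition \ref{basin} gives
\[
|\tau(F_j^{n_0}(m))-n_0-\zeta|\le1 .
\]
The compact set $F^{n_0}(\overline U)$ does not meet $\Sigma$. So $\zeta$ is bounded independently of $j$.

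Thus, for large $j$, the ball $U$ misses the image under $\Psi_j$ of the two ends $|\Re\zeta|=2j+1$ of $K_j^+$. It also misses $\Psi_j(Q_j)$, and hence the whole boundary of $\Psi_j(K_j^+)$. As $U$ meets $\Psi_j(K_j^+)$ for large $j$, we conclude that $U\subset\Psi_j(K_j^+)\subset\Omega$.

\subsection*{End of the proof in case (2)}
Since $F^{-1}(P)\subset\intr P$, the iterates of $F^{-1}$ converge uniformly on $P$ to a repelling fixed point $m_-$ of $F$. By \eqref{trap}, the same holds on $\Psi(C_1)$. We have $\Psi(\overline D)=\bigcup_{n\in\mathbb Z}F^n(\Psi(C_1))$. So $\Psi$ has the stated limits at the two ends, $\Omega$ is bounded, and
\[
\partial\Omega=\Psi(\partial D)\cup\{0,m_-\}.
\]

Neither $0$ nor $m_-$ belongs to $V$. Suppose that $\Psi(m)\in V$ for some $m\in\partial D$, and take a ball $U\ni\Psi(m)$ of the basis with $\overline U\subset V$. Since $D$ is the interior of $\overline D$, the point $m$ is a limit of points outside $\overline D$. Hence there are $m_j\in Q_j$ with $m_j\to m$.

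For a fixed large $i$ and all large $j$, the point $m_j$ lies in the $r_{j-1}/2$-neighborhood of $C_i$. By \eqref{comp} and the Lipschitz bound, $\Psi_j(m_j)\to\Psi(m)$. So every large $j$ with $U_j=U$ is expelling, which contradicts \eqref{finite}. Therefore $V\cap\partial\Omega=\emptyset$, and $V=\Omega$. \qed

\section{The proofs of the corollaries}

We first consider a convex domain $D$ with $T(D)=D$. A closed convex $T$-invariant set is an intersection of half-spaces $\{\Re(ib\zeta+\ell(Y))\le c\}$, with $b$ real and $\ell$ linear. The functions defining them are pluriharmonic on $\X$, and on $\X$ the plurisubharmonic and holomorphic hulls coincide \cite{Ho}. Hence $N=\pi(D)$ is pseudoconvex and Runge, and $\overline N$ is $\mathcal O(\X)$-convex if it is compact.

\begin{proof}[Proof of Corollary \ref{cor1}]
If $\partial D$ is smooth and strongly pseudoconvex, then Theorem \ref{main}(2) shows that the same is true of $\partial\Omega\setminus\{0,m_-\}$.

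For (1), take the convex domain
\[
D:=\Big\{|\Im\zeta|<\pi/2,\ \sum|Y_j|^2<\cos\Im\zeta\Big\}.
\]
The map $(\zeta,Y)\mapsto(e^\zeta,e^{\zeta/2}Y)$ sends $D$ onto the Siegel model of the ball. It identifies $\overline D$ with the closed ball minus two boundary points, which correspond to $\Re\zeta\to\pm\infty$. So Theorem \ref{main}(2) gives the claim.

For (2), let $s:=e^{2\pi i\zeta}-Y_1\cdots Y_{k-1}$, and let $N_0\subset\X$ be the pseudoconvex Runge open set $\{|s-1|<1/2\}$. The holomorphic form
\[
\alpha:=\frac{d(Y_1/s)\wedge dY_2\wedge\dots\wedge dY_{k-1}}{1+(Y_1/s)Y_2\cdots Y_{k-1}}
\]
is defined on $\pi^{-1}(N_0)$. It is closed, being the pull-back of a form of top degree. The set
\[
Z:=\{\zeta\in[0,1],\ s=1,\ |Y_1|=\dots=|Y_{k-1}|\}
\]
is a $(k-1)$-cycle, namely the suspension of a torus. On it,
\[
\alpha=2\pi i\,d\zeta\wedge\frac{dY_2}{Y_2}\wedge\dots\wedge\frac{dY_{k-1}}{Y_{k-1}},
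\]
so that $\int_Z\alpha\ne0$.

Take a smooth strictly plurisubharmonic exhaustion function of $N_0$ and a regular sublevel set containing $\pi(Z)$. Let $N$ be its component which contains $\pi(Z)$. Then $\overline N$ is compact and $\mathcal O(\X)$-convex. Since $Z$ joins the origin to its image under $T$, the set $D:=\pi^{-1}(N)$ is connected. We have $H^{k-1}(D,\C)\ne0$, and Theorem \ref{main}(2) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Apply Theorem \ref{main}(1) to $\C\times D'$, to $\{|\Im\zeta|<1\}\times D'$, and to the convex domain after a linear change of coordinates.

By Frankel's rescaling \cite{Fr} (see the proof of \cite[Proposition 5.1]{Zi}), a bounded convex domain with $C^1$ boundary and non-compact automorphism group is biholomorphic to a convex domain invariant under a one-parameter group of translations. So it occurs. Conversely, on a non-recurrent attracting component the iterates of $F$ leave every compact set, so the automorphism group is not compact.
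\end{proof}

\end{document}
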